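\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lob}{Lob}

\begin{document}

\title{Random surfaces with a wall and universality of the discrete Jacobi process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Borodin and Kuan found the discrete Jacobi process as the local limit of the
Plancherel measures for $O(\infty)$ near a reflecting wall. We prove that it
is the local limit near the wall for random lozenge tilings with arbitrary
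boundary conditions, as soon as the level under observation carries a
macroscopic number of vertical lozenges. Its parameter is given by the normal
derivative of the limit shape, which is shown to exist.

We also prove that a Gibbs measure on tilings of the half-plane is a mixture
of discrete Jacobi processes if it is invariant under translations along the
wall, or if one level has positive upper density of vertical lozenges.

The results hold for a family of walls that includes the orthogonal and the
symplectic ones.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about what a random stepped surface looks like at a finite
distance from a wall. We begin with the class of measures that we consider
and with its best known members.

\smallskip
\noindent\textbf{Lozenge tilings with a wall.}
A lozenge tiling of a region in the right half-plane can be recorded on the
sites $(y,m)\in\Z_{\ge0}\times\Z$ with $y+m$ odd; we call $m$ the
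\emph{level}. Centers of vertical lozenges are \emph{particles}, and the other
sites are \emph{holes}. Particles on adjacent levels interlace, while holes
form nonintersecting paths with steps $\pm1$. Fix $w\in(0,2]$ and give a
tiling a factor $w$ for each visit of a path to the wall $y=0$. A random
tiling is \emph{Gibbs} in a finite region if, given the tiling outside, it is
distributed according to these weights. The case $w=2$ is the reflecting
wall, and $w=1$ is the uniform measure.

\smallskip
\noindent\textbf{Surface growth and characters.}
Characters of $SO(M)$ and of $O(\infty)$ define Gibbs measures with $w=2$,
known as central measures. Characters of symplectic groups lead to $w=1$.
Borodin and Kuan \cite{BK} identified the Plancherel measures for $O(\infty)$
with the fixed time distributions of a growth process, and computed their
correlation kernel. From this formula they deduced \cite[Theorem 5.7]{BK}
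that the large time limit near the wall is a determinantal process, whose
kernel they named the \emph{discrete Jacobi kernel}. We denote this process,
and its analog for general $w$, by $\PP_\rho$. Here $\rho\in[0,1]$ is the
density of holes far from the wall.

Limits at the wall have since been computed for a discrete time dynamics
\cite{K1}, for the Plancherel measures for $Sp(\infty)$ \cite{C}, for the
Jacobi growth process with packed \cite{CK} or nearly packed \cite{K2} initial
condition, and for measures coming from skew Howe duality \cite{NNS}. Each of
these works treats a particular family of measures with an explicit kernel.
For general domains, Aggarwal \cite{A} proved universality of the local
statistics at interior points of the liquid region, and Aggarwal and Gorin
\cite{AG} proved convergence to the GUE corners process at turning points.
Neither result applies at a wall, and we know of no earlier theorem at the
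wall for general boundary conditions.

\smallskip
\noindent\textbf{Results.}
Our main result, Theorem \ref{Main}, extends \cite[Theorem 5.7]{BK} from the
Plancherel measures to general Gibbs measures. Let $H_N(x,m)$ count the holes
on level $m$ to the left of $x$ in a random tiling that is Gibbs in the
rectangle $[0,N]\times[-\tau N,\tau N]$. Suppose that $N^{-1}H_N(Nx,Nm)$ tends
to a nonrandom function $h(x,m)$, and that $h(1,0)<\frac12$. The last
condition says that level $0$ has order $N$ particles in the rectangle, no
matter where. Then the limit
\[
\rho=\lim_{x\to0^+}\frac{2h(x,0)}{x}
\]
exists, and the tiling near the origin converges to $\PP_\rho$. We do not
assume that $h$ is smooth or that the origin is in the liquid region. The
condition $h(1,0)<\frac12$ cannot be dropped, see the end of Section
\ref{Classification}.

For deterministic boundary conditions no limit shape needs to be assumed
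either. Theorem \ref{Uniform} says that the local statistics are close to
some $\PP_\rho$, uniformly over all finite domains containing the rectangle
and all boundary conditions that put on average at least $cN$ particles on
level $0$ of the rectangle. In particular, this holds uniformly over
irreducible representations of $SO(M)$ and extreme characters of $O(\infty)$
(Corollary \ref{Characters}).

Finally, Theorem \ref{Liouville} describes Gibbs measures on the whole
half-plane. Those that are invariant under translations along the wall are
exactly the mixtures of the $\PP_\rho$. This is a half-plane counterpart of
Sheffield's classification \cite{Sh}. If level $0$ has positive upper density
of particles, the same conclusion holds with no invariance assumption.

All of our limits are on the lattice scale, and we obtain no rate of
convergence. We do not treat the symmetric Pearcey scaling of \cite{BK}, or
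the position dependent weights that correspond to general Jacobi parameters in
\cite{CK}.

\smallskip
\noindent\textbf{Method.}
The height function vanishes on the wall. Hence, to identify a local limit, it
is enough to place it between $\PP_{\rho-\varepsilon}$ and
$\PP_{\rho+\varepsilon}$ in the stochastic order. This cannot be done directly
in a large rectangle, because near its two corners on the wall an error $o(N)$
in the boundary values outweighs a change of slope by $\varepsilon$. In
Section \ref{Flat} we reduce this error, one scale at a time, to a tight
random constant, using a saddle-shaped random surface as a barrier. Section
\ref{Jacobi} shows that a tight error is harmless. In Section
\ref{Asymptotics} we prove that the limit shape is differentiable at the wall,
which allows the iteration to start.

Several ideas are borrowed. Monotonicity and martingale concentration for
height functions go back to \cite{CEP}, and cluster swapping is from
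\cite{Sh}. Local comparison with a solvable tiling model is due to Laslier and
Toninelli \cite{LT}, and a multiscale analysis of tilings in the bulk was
carried out in \cite{A}. Our iteration is modeled on improvement of flatness
for elliptic equations, cf.\ \cite{Sa}, and Section \ref{LimitShape} uses
Hopf's classical barrier. We handle kernels as spectral projections, as in
\cite{BO}, and estimate a trace by spin coherent states, as in \cite{Li}. The
general results that we quote are stated in Appendix \ref{App}.

\section{Measures on Height Functions}
\subsection{Gibbs Measures}

Let $V=\{(x,m)\in\Z^2: x+m\text{ even}\}$, and join $v$ to $v+e$ by an edge
for $e\in\{(1,1),(1,-1),(2,0)\}$. This is the triangular lattice. For
$\Lambda\subset V$, let $\partial\Lambda$ be the set of neighbors of $\Lambda$
outside $\Lambda$. A \emph{height function} on a subset of $V$ is an integer
valued function such that
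\[
H(v+e)-H(v)\in\{0,1\}
\]
for these three vectors $e$, whenever both values are defined. The maximum and
the minimum of two height functions are height functions. A site $(y,m)$ with
$y+m$ odd is a hole if $H(y+1,m)-H(y-1,m)=1$, and a particle otherwise. The
level lines of $H$ are the nonintersecting paths of the introduction.

We say that $H$ \emph{has a wall} if $H(x,m)=0$ for $x\le0$. In that case we
only consider sites with $y\ge0$, and $0\le H(x,m)\le\lceil x/2\rceil$ for
$x\ge0$. A path visits $(0,m)$ if and only if $H(1,m)=1$.

The parameter $w\in(0,2]$ is fixed throughout. Let $\Lambda\subset V$ be
finite. A random height function $H$, defined at least on
$\Lambda\cup\partial\Lambda$, is \emph{Gibbs in $\Lambda$} if, given its
values outside $\Lambda$, the probability of each extension to $\Lambda$ is
proportional to
\[
\prod_{(1,m)\in\Lambda}w^{H(1,m)}.
\]
This property passes to subsets of $\Lambda$ and to limits in distribution,
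and it is preserved by $H\mapsto H+1$. For $\Lambda\subset\{x\ge2\}$ it means
that the conditional law is uniform. If $H$ has a wall and $S\subset\R^2$ is a
rectangle, then ``Gibbs in $S$'' means Gibbs in $S\cap V\cap\{x\ge1\}$. Set
\[
B_R=[0,R]\times[-R,R].
\]
A \emph{half-plane Gibbs measure} is the law of a height function on $V$ with
a wall that is Gibbs in every $B_R$. A \emph{shift} is a translation of $m$ by
an even integer.

\emph{Local convergence} is convergence of the laws of the restrictions to
each finite set. In the presence of a wall it is equivalent to convergence of
all correlation functions of the particles. We write $\mu\preceq\nu$ if
$\int f\,d\mu\le\int f\,d\nu$ for every increasing function $f$ of finitely
many heights. This relation is preserved by local limits, and
$\mu\preceq\nu\preceq\mu$ implies $\mu=\nu$.

The central measures of \cite[Sections 2.2--2.3]{BK} give a weight $\frac12$
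to each particle at $y=0$. They are therefore Gibbs with $w=2$ on the levels
$m\ge1$, with no particles on level $0$. Level $m$ corresponds to the group
$SO(m+1)$.

\subsection{Preliminary Lemmas}

\begin{lemma}\label{Swap}
Let $H$ and $H'$ be independent and Gibbs in $\Lambda$. On the same
probability space there is a height function $\tilde H$, with the same law as
$H$ and equal to $H$ outside $\Lambda$, such that $\tilde H(v)\le H'(v)$ for
every $v\in\Lambda$ that is not joined to $\partial\Lambda$ by a path in
$\{H>H'\}$. In particular, $\tilde H\le H'$ on $\Lambda$ whenever $H\le H'$ on
$\partial\Lambda$.
\end{lemma}
\begin{proof}
Along an edge, $H-H'$ changes by at most $1$. So it has constant sign on each
connected component of $\{H\ne H'\}\subset\Lambda\cup\partial\Lambda$.
Exchange $H$ and $H'$ on all components that do not meet $\partial\Lambda$.
Since $H=H'$ at the neighbors of such a component, the result
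$(\tilde H,\tilde H')$ is a pair of height functions. This operation is an
involution. It preserves the values outside $\Lambda$ and the product of the
two weights, so it preserves the law of the pair. The inequality
$\tilde H>H'$ can only hold on a component of $\{H>H'\}$ that meets
$\partial\Lambda$.
\end{proof}

\begin{lemma}\label{Variance}
Let $H$ have a wall, be Gibbs in a finite set $\Lambda\subset\{x\ge1\}$, and
be deterministic outside $\Lambda$. If $\Lambda$ contains all $(x',m)\in V$
with $1\le x'\le x$, then $\Var H(x,m)\le x$.
\end{lemma}
\begin{proof}
Reveal the values $H(x',m)$ from left to right. There are at most $x$ steps,
and at each step there are at most two possible values, which differ by $1$.
Let $H^0$ and $H^1$ have the two conditional laws. They are Gibbs in the
unrevealed part of $\Lambda$, and elsewhere they are deterministic with
$H^0\le H^1\le H^0+1$. Lemma \ref{Swap} gives
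$0\le\E H^1(x,m)-\E H^0(x,m)\le1$. Thus the increments of the martingale of
conditional expectations of $H(x,m)$ are bounded by $1$.
\end{proof}

\section{The Discrete Jacobi Process}\label{Jacobi}
\subsection{The Correlation Kernel}

Let $A$ be the symmetric operator on $\ell^2(\Z_{\ge0})$ whose nonzero entries
are
\[
A(0,1)=A(1,0)=\sqrt w,\qquad A(y,y+1)=A(y+1,y)=1\quad(y\ge1).
\]
For $w=2$, the orthonormal basis $1,\sqrt2\cos\theta,\sqrt2\cos2\theta,\dots$
of $L^2([0,\pi],d\theta/\pi)$ identifies $A$ with multiplication by
$2\cos\theta$. Comparing entries, we get $\|A\|\le2$ for all $w\le2$. Moreover
$A$ has no eigenvalues, because for $|\lambda|\le2$ the recurrence
$f(y+1)+f(y-1)=\lambda f(y)$ has no nonzero solution that decays at infinity.

For $0<\rho<1$, set $\kappa=2\cos(\pi\rho/2)$ and
\begin{equation}\label{Kernel}
K_\rho(y_1,m_1;y_2,m_2)=
\begin{cases}
\bigl(A^{m_1-m_2}\one_{|A|>\kappa}\bigr)(y_1,y_2),&m_1\le m_2,\\[2pt]
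-\bigl(A^{m_1-m_2}\one_{|A|\le\kappa}\bigr)(y_1,y_2),&m_1>m_2.
\end{cases}
\end{equation}
Let $\PP_0$ be the delta measure on the configuration with no holes, and
$\PP_1$ the delta measure on the configuration with no particles. Neither
configuration admits a finite modification, so both measures are Gibbs.

\begin{proposition}\label{Existence}
For $0<\rho<1$ there is a shift invariant half-plane Gibbs measure $\PP_\rho$
whose holes form a determinantal process with kernel $K_\rho$. The family
$\PP_\rho$, $0\le\rho\le1$, is continuous for local convergence.
\end{proposition}
\begin{proof}
Let $A_\ell$ be the restriction of $A$ to $\{0,\dots,2\ell-1\}$. It exchanges
even and odd sites. Let $s_1,\dots,s_k$ be the singular values of its
off-diagonal block that exceed $\kappa$. Let $f_i$ be the vector whose even and
odd parts are the corresponding unit singular vectors, so that
$A_\ell f_i=s_if_i$. For $k$-point sets $Y=\{y_1<\dots<y_k\}$ and $Y'$, one
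consisting of even sites and the other of odd sites, put
\[
\Psi(Y)=\det[f_i(y_j)],\qquad T(Y,Y')=\det[A(y_i,y'_j)]=\prod_iA(y_i,y'_i).
\]
The last equality holds because steps $\pm1$ from distinct sites of the same
parity cannot cross. The nonnegative matrix $T$ is the $k$th exterior power of
the block. Its largest singular value $s=s_1\cdots s_k$ is simple, with unit
singular vectors given by $\Psi$. By the Perron--Frobenius theorem we may take
$\Psi\ge0$. Therefore
\[
s^{m'-m''}\,\Psi(Y_{m'})\prod_{m=m'}^{m''-1}T(Y_m,Y_{m+1})\,\Psi(Y_{m''}),
\qquad m'<m'',
\]
is a consistent family of probability measures on $k$ nonintersecting paths.
Each visit to $0$ at an intermediate level contributes $w$. So the resulting
height function is Gibbs in any given $B_R$ once $\ell$ is large. By
Proposition \ref{EM}, the holes are determinantal with kernel
\[
-\one_{m_1>m_2}A_\ell^{m_1-m_2}(y_1,y_2)
+\sum_{i=1}^ks_i^{m_1-m_2}f_i(y_1)f_i(y_2).
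\]
Since $y_1-y_2\equiv m_1-m_2\pmod2$, this is \eqref{Kernel} with $A_\ell$ in
place of $A$.

For fixed $j\ge0$ and large $\ell$ we have $A_\ell^j(y_1,y_2)=A^j(y_1,y_2)$.
So the spectral measures converge weakly as $\ell\to\infty$. The limit has no
atoms, hence the kernels converge to $K_\rho$, and we obtain $\PP_\rho$ as a
local limit. The absence of atoms also shows that $K_\rho$ is continuous in
$\rho\in(0,1)$, and that its diagonal entries tend to $0$ as $\rho\to0$ and to
$1$ as $\rho\to1$.
\end{proof}

\noindent\textbf{Remark.} For $w=2$ this is the process of \cite{BK}. Indeed,
write $y=2s+a+\frac12$ and $m=2n+a-\frac12$ with $a=\pm\frac12$, and put
$t=-\cos2\theta$ for $0\le\theta\le\pi/2$. In the notation of \cite{BK},
\[
(2\cos\theta)^2=2(1-t),\qquad
\cos y\theta=(-1)^s\Bigl(\frac{1-t}2\Bigr)^{(2a+1)/4}\mathsf J_s^{(a,-1/2)}(t).
\]
This substitution turns the particle kernel $\delta-K_\rho$ into the discrete
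Jacobi kernel $L(n_1,a_1,s_1,n_2,a_2,s_2;u)$ with
\[
u=-\cos\pi\rho,
\]
conjugated by $(-1)^{s+n}2^{m/2}W^{(a,-1/2)}(s)^{-1/2}$.

\subsection{Ergodic Properties}

\begin{lemma}\label{Properties}
Let $0<\rho<1$, and let $H$ have law $\PP_\rho$.

(a) Almost surely, $H(x,m)=\rho x/2+o(x+|m|)$ as $x+|m|\to\infty$, $x\ge0$.

(b) Let $E$ be an event of positive probability and $S$ an infinite set of
even integers. Almost surely, the shift of $E$ by $m$ occurs for infinitely
many $m\in S$.

(c) Let $\rho^-<\rho<\rho^+$ and $r\ge0$. Each of the events
\begin{align*}
&\{H(x,0)\ge\min(x/2,\ \rho^-x/2+r)\text{ for all even }x\ge0\},\\
&\{H(x,0)\le\max(0,\ \rho^+x/2-r)\text{ for all even }x\ge0\}
\end{align*}
has positive probability.
\end{lemma}
\begin{proof}
(a) For $y>j$, the entry $A^j(y,y)$ is the $j$th moment of $2\cos\theta$ with
$\theta$ uniform on $[0,\pi]$. Therefore $\one_{|A|>\kappa}(y,y)\to\rho$ as
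$y\to\infty$, and $\E H(x,m)=\rho x/2+o(x)$ uniformly in $m$. On one level the
kernel is symmetric. By Proposition \ref{Hoeffding}, the probability that
$H(x,m)$ deviates from its mean by more than $(x+|m|)^{2/3}$ is summable over
$(x,m)$. Apply the Borel--Cantelli lemma.

(b) The kernel $\kappa^{m_2-m_1}K_\rho$ defines the same process. By dominated
convergence and the absence of atoms at $\pm\kappa$, it tends to $0$ as
$|m_1-m_2|\to\infty$ with $y_1,y_2$ fixed. So the correlation functions of two
distant groups of sites factorize in the limit, and the shift is mixing. Hence
the average of the indicators of the shifts of $E$ over $j$ distinct elements
of $S$ tends to $\Prob(E)>0$ in $L^2$ as $j\to\infty$. This implies (b).

(c) By (a), there is almost surely an even $X\ge0$ such that both inequalities
hold for $x\ge X$. The functions
\[
\max\Bigl(H,\ \frac{\min(X,\,x-|m|)}2\Bigr),\qquad
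\min\Bigl(H,\ \frac{\max(0,\,x+|m|-X)}2\Bigr)
\]
are height functions with a wall, and they belong to the first and the second
event, respectively. By (a) and $0<\rho<1$, each differs from $H$ at finitely
many vertices. So for large $R$, with positive probability, the values of $H$
outside $B_R$ have an extension in the required event. By the Gibbs property
that extension has positive conditional probability.
\end{proof}

\subsection{Comparison with Other Gibbs Measures}

\begin{proposition}\label{Sandwich}
Let the law $\mu$ of $H$ be a half-plane Gibbs measure, and let $0<\rho<1$.
For even $m$ set
\[
D_m^\pm=\sup_{x\ge0,\ x\text{ even}}\pm\bigl(H(x,m)-\rho x/2\bigr).
\]
If $\sup_m\Prob(D_m^+>r)\to0$ as $r\to\infty$, then $\mu\preceq\PP_\rho$. If
$\sup_m\Prob(D_m^->r)\to0$ as $r\to\infty$, then $\PP_\rho\preceq\mu$.
\end{proposition}
\begin{proof}
Consider the first statement. Let $\rho<\rho'<1$, and let $H'$ have law
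$\PP_{\rho'}$ and be independent of $H$. We claim that all components of
$\{H>H'\}$ are almost surely finite.

The probability that $D_m^+\le r$ for infinitely many $m>0$ is at least
$\inf_m\Prob(D_m^+\le r)$, and the same is true for $m<0$. So almost surely
there is an integer $r$ for which $S=\{m:D_m^+\le r\}$ is unbounded in both
directions. For $m\in S$ and even $x\ge0$,
\[
H(x,m)\le\min(x/2,\ \rho x/2+r).
\]
Condition on $H$ and apply Lemma \ref{Properties}(b),(c) to $H'$. We find
arbitrarily large positive and negative $m\in S$ such that $H\le H'$ on all of
level $m$. A component of $\{H>H'\}$ cannot cross such a level. Also, each
level contains finitely many points of $\{H>H'\}$. This follows from Lemma
\ref{Properties}(a), the finiteness of all $D_m^+$, and the bound
$H(x,m)\le H(x+1,m+1)$ for odd $m$. The claim is proved.

Let $f$ be an increasing function of the heights on a finite set $W$, with
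values in $[0,1]$. Apply Lemma \ref{Swap} with
$\Lambda=B_R\cap V\cap\{x\ge1\}$ for large $R$:
\[
\E f(H)\le\E f(H')+
\Prob\bigl(W\text{ is joined to }\partial\Lambda\text{ in }\{H>H'\}\bigr).
\]
Since $H=H'$ for $x\le0$, the last term tends to $0$ as $R\to\infty$. Thus
$\mu\preceq\PP_{\rho'}$, and we let $\rho'\downarrow\rho$.

For the second statement take $0<\rho'<\rho$ and argue in the same way with
$\{H'>H\}$. Now $H(x,m)\ge\max(0,\rho x/2-r)$ when $D_m^-\le r$, and one uses
the second event of Lemma \ref{Properties}(c).
\end{proof}

\section{Flat Boundary Conditions}\label{Flat}

This section is devoted to the following result.

\begin{theorem}\label{FlatTheorem}
Let $0\le\rho<1$ and $R_N\to\infty$. Let $H_N$ have a wall and be Gibbs in
$B_{R_N}$. If
\[
\frac1{R_N}\max_{B_{R_N}\cap V}\bigl|H_N(x,m)-\rho x/2\bigr|\to0
\quad\text{in probability},
\]
then the law of $H_N$ converges locally to $\PP_\rho$.
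\end{theorem}

In Section \ref{Krawtchouk} we study an auxiliary surface without a wall. In
Section \ref{BarrierSection} we cut a barrier out of it. Section
\ref{ScaleSection} uses the barrier to pass from scale $R$ to scale $R/4$, and
Section \ref{Iteration} iterates this step.

\subsection{The Krawtchouk Process}\label{Krawtchouk}

Let $\Delta$ be the Vandermonde determinant. Consider the Markov chain
$\xi_1<\dots<\xi_n$ that starts from $(0,1,\dots,n-1)$ at time $m=n$ and has
transition probabilities
\[
\frac{\Delta(\xi')}{\Delta(\xi)}\prod_{i=1}^n
\Bigl(\frac14\Bigr)^{\xi_i'-\xi_i}\Bigl(\frac34\Bigr)^{1-(\xi'_i-\xi_i)},
\qquad\xi'-\xi\in\{0,1\}^n.
\]
K\"onig, O'Connell and Roch \cite{KOR} proved that these sum to $1$, and that
the law at time $m$ is the Krawtchouk ensemble. That is, it is proportional to
$\Delta(\xi)^2\prod_ip_m(\xi_i)$, where $p_m$ is the binomial distribution
with parameters $m-1$ and $\frac14$. As for every orthogonal polynomial
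ensemble, this law is determinantal. Its kernel is the orthogonal projection
$Q$ in $\ell^2(\{0,\dots,m-1\})$ onto the span of $\xi^j\sqrt{p_m(\xi)}$,
$0\le j<n$.

Place holes at the sites $(2\xi_i(m)-m+1,\,m)$. Their height function is
\[
G_n(x,m)=\#\{i:\xi_i(m)<(x+m)/2\},\qquad(x,m)\in V,\ m\ge n.
\]
The probability of a finite trajectory depends only on its length and its
endpoint. So on any finite subset of $\{m>n\}$, the conditional law of $G_n$
given its other values is uniform.

Let $\zeta=(\zeta_0,\zeta_1)$ be a uniformly random unit vector in
$\mathbb C^2$, and let $e_0=(\frac{\sqrt3}2,\frac12)$,
$e_1=(-\frac12,\frac{\sqrt3}2)$. The variables $\alpha=|\zeta_1|^2$ and
$\beta=|\langle\zeta,e_1\rangle|^2$ are both uniform on $[0,1]$. Define
\[
F(a,b)=\Prob(\alpha<a,\ \beta<b),\qquad
\Phi(x,m)=m\,F\Bigl(\frac{x+m}{2m},\frac1m\Bigr).
\]

\begin{lemma}\label{Mean}
For $m>n$ and $|x|<m$ we have $\E G_n(x,m)=n\Phi(x/n,m/n)+O(\sqrt m)$, with an
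absolute constant.
\end{lemma}
\begin{proof}
Put $a=(x+m)/(2m)$ and $b=n/m$. Then $\E G_n(x,m)=\tr(PQ)$, where $P$ is the
projection onto the coordinates $\xi<am$. Identify $\ell^2(\{0,\dots,m-1\})$
with $\mathrm{Sym}^{m-1}\mathbb C^2$, so that $Z=\zeta^{\otimes(m-1)}$ has
coordinates $\binom{m-1}{\xi}^{1/2}\zeta_0^{m-1-\xi}\zeta_1^\xi$. The
coordinates of $(e_0+ze_1)^{\otimes(m-1)}$ are
\[
\sqrt{p_m(\xi)}\,(1-z/\sqrt3)^{m-1-\xi}(1+\sqrt3z)^\xi,
\]
and the coefficient of $z^j$ is $\sqrt{p_m(\xi)}$ times a polynomial in $\xi$
of degree at most $j$. So $Q$ is the projection onto the first $n=bm$ vectors
of the orthonormal basis of $\mathrm{Sym}^{m-1}\mathbb C^2$ built from
$e_0,e_1$.

It follows that $\|PZ\|^2$ is the probability that a binomial variable with
parameters $m-1,\alpha$ is less than $am$. The same holds for $\|QZ\|^2$ with
$\beta,b$ in place of $\alpha,a$. Hoeffding's inequality gives
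\[
\|PZ-\one_{\alpha<a}Z\|\le e^{-(m-1)(\alpha-a)^2},\qquad
\|QZ-\one_{\beta<b}Z\|\le e^{-(m-1)(\beta-b)^2}.
\]
Both bounds have expectation $O(m^{-1/2})$. By Schur's lemma for $U(2)$, the
expectation of the projection onto $Z$ is $1/m$ times the identity. Therefore
\[
\tr(PQ)=m\,\E\langle QZ,PZ\rangle=mF(a,b)+O(\sqrt m).\qedhere
\]
\end{proof}

\begin{lemma}\label{Saddle}
For $0<\rho<1$, let $m_\rho=8/(5-3\cos\pi\rho)\in(1,4)$ and
$z_\rho=(m_\rho/2,m_\rho)$. Then $\Phi$ is smooth near $z_\rho$, and
\[
\Phi_x(z_\rho)=\rho/2,\qquad\Phi_m(z_\rho)=0,\qquad\Phi_{mm}(z_\rho)>0.
\]
\end{lemma}
\begin{proof}
We have $4\beta=1+2\alpha-2\sqrt{3\alpha(1-\alpha)}\cos\vartheta$, where the
angle $\vartheta$ is uniform and independent of $\alpha$. Hence
\begin{equation}\label{Fa}
F_a(a,b)=\frac1\pi\arccos\frac{1+2a-4b}{2\sqrt{3a(1-a)}}
\end{equation}
wherever the fraction lies in $(-1,1)$. Also $F(a,b)=F(b,a)$, since a
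reflection exchanges $(0,1)$ and $e_1$. The segment $x=m/2$, $1<m<4$,
corresponds to $a=\frac34$, $\frac14<b<1$. On it,
\[
F_a=\frac1\pi\arccos\frac{5-8b}3,\qquad
F_b=\frac1\pi\arccos\Bigl(-\sqrt{\frac{1-b}{3b}}\,\Bigr).
\]
Both arguments lie in $(-1,1)$, so $F$ is smooth near the segment. Since
$\Phi_x=F_a/2$, we get $\Phi_x(z_\rho)=\rho/2$. Differentiating in $b$,
\[
F_{ab}=\frac1{\pi\sqrt{(b-1/4)(1-b)}},\qquad bF_{bb}=-\frac14F_{ab}.
\]
On the segment $\Phi_m=F-\frac14F_a-bF_b$, and the derivative of this
expression in $b$ is $-\frac14F_{ab}-bF_{bb}=0$. Its limit as $b\to1$ is
$\frac34-\frac14-\frac12=0$. So $\Phi_m(m/2,m)=0$ for $1<m<4$, and therefore
$\Phi_{mm}=-\frac12\Phi_{xm}$ on the segment. Finally, \eqref{Fa} reads
\[
\cos(2\pi\Phi_x)=\frac{2m+x-4}{\sqrt{3(m^2-x^2)}}.
\]
The $m$-derivative of the right side has the sign of $4m-mx-2x^2$, which
equals $m(4-m)>0$ at $x=m/2$. Thus $\Phi_{xm}<0$ on the segment.
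\end{proof}

\subsection{The Barrier}\label{BarrierSection}

\begin{proposition}\label{Barrier}
Let $I\subset(0,1)$ be a compact interval. There are constants
$C_0,\eta_*,R_*>0$ with the following property. For $\rho\in I$, $R\ge R_*$
and $R^{-1/4}\le\eta\le\eta_*$, there is a random height function $G$ on
$[-R,R]^2\cap V$ such that

(a) if $\Lambda\cup\partial\Lambda\subset[-R,R]^2$, then the conditional law
of $G$ given its values outside $\Lambda$ is uniform;

(b) with probability at least $1-1/R$, everywhere on $[-R,R]^2\cap V$,
\[
\Bigl|G(x,m)-\frac{\rho x}2-\frac{\eta m^2}R-\frac{\eta R}{32}\Bigr|
\le C_0\eta|x|+\frac{\eta R}{64}.
\]
\end{proposition}
\begin{proof}
All constants below depend only on $I$. Take
$n=\lceil\Phi_{mm}(z_\rho)R/(2\eta)\rceil$, which is of order $R/\eta$. Choose
$v_0\in V$ within distance $2$ of $nz_\rho$, and set
\[
G(v)=G_n(v_0+v)-\lfloor n\Phi(z_\rho)-\eta R/32\rfloor.
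\]
For $v\in[-R,R]^2$, the point $(v_0+v)/n$ is within $O(\eta)$ of $z_\rho$. If
$\eta_*$ is small, it lies in a fixed compact neighborhood of
$\{z_\rho:\rho\in I\}$ on which $\Phi$ is smooth and $|x|<m$, $1<m<4$. This
gives (a). Lemmas \ref{Mean} and \ref{Saddle} and Taylor's formula give
\[
\E G(x,m)=\frac{\eta R}{32}+\frac{\rho x}2
+\frac{\Phi_{xx}x^2+2\Phi_{xm}xm+\Phi_{mm}m^2}{2n}
+O\Bigl(\frac{R^3}{n^2}+\sqrt n\Bigr),
\]
with derivatives taken at $z_\rho$. The first two quadratic terms together are
at most $C_0\eta|x|$ in absolute value, for a suitable $C_0$. The third is
$\eta m^2/R+O(1)$. Since $\eta\ge R^{-1/4}$, the total error is
\[
O\bigl(\eta^2R+\sqrt{R/\eta}\,\bigr)=\eta R\cdot O(\eta+R^{-1/8}).
\]
This is at most $\eta R/128$ if $\eta_*$ is small and $R_*$ is large. By
Proposition \ref{Hoeffding}, for some $c>0$,
\[
\Prob\bigl(|G(v)-\E G(v)|>\eta R/128\bigr)\le2e^{-c\eta^3R}\le2e^{-cR^{1/4}}.
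\]
A union bound over $v$ proves (b).
\end{proof}

\subsection{Passing to a Smaller Scale}\label{ScaleSection}

Let $U^\pm(R,\rho,\eta)$ be the set of height functions $H$ that satisfy
\[
\pm\bigl(H(x,m)-\rho x/2\bigr)\le\eta R\quad\text{on }B_R\cap V.
\]

\begin{proposition}\label{Step}
Let $I\subset(0,1)$ be a compact interval. There are constants
$C,\eta_*,R_*>0$ with the following property. If $\rho\in I$, $R\ge R_*$,
$R^{-1/4}\le\eta\le\eta_*$, and $H$ has a wall and is Gibbs in $B_R$, then for
either sign
\[
\Prob\Bigl(H\in U^\pm(R,\rho,\eta),\ \
H\notin U^\pm\bigl(\tfrac R4,\,\rho\pm C\eta,\,\tfrac\eta2\bigr)\Bigr)\le\frac1R.
\]
\end{proposition}
\begin{proof}
Take the constants of Proposition \ref{Barrier} for a compact interval
$I'\subset(0,1)$ whose interior contains $I$. Decrease $\eta_*$ so that
$\rho\pm2(C_0+1)\eta\in I'$, and increase $R_*$ so that $R_*\ge256$. Then
$\eta R\ge64$. Set $C=4C_0+2$.

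Let $G$ be the barrier with parameter $\rho+2(C_0+1)\eta$, independent of $H$.
With probability at least $1-1/R$, on $B_R\cap V$,
\begin{equation}\label{TwoSided}
\eta x+\frac{\eta m^2}R+\frac{\eta R}{64}\ \le\ G-\frac{\rho x}2\ \le\
\frac{C\eta x}2+\frac{\eta m^2}R+\frac{3\eta R}{64}.
\end{equation}
Let $\Lambda=\{(x,m)\in V:2\le x\le R-2,\ |m|\le R-1\}$ and
$\Gamma=(B_R\cap V)\setminus\Lambda$. Then $\partial\Lambda\subset\Gamma$, and
both $H$ and $G$ are Gibbs in $\Lambda$. Let $\tilde H$ be given by Lemma
\ref{Swap} with $H'=G$.

Suppose that \eqref{TwoSided} holds and that $\tilde H\in U^+(R,\rho,\eta)$. We
check that $H=\tilde H\le G$ on $\Gamma$. Where $x\le1$, we have
$|H-\rho x/2|\le1\le\eta R/64$. On the rest of $\Gamma$ we have
$x+m^2/R\ge R-2$, so the left side of \eqref{TwoSided} is at least $\eta R$.
Lemma \ref{Swap} now gives $\tilde H\le G$ on $B_R\cap V$. On $B_{R/4}$ the
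right side of \eqref{TwoSided} is at most $C\eta x/2+7\eta R/64$, and
$7\eta R/64<\frac\eta2\cdot\frac R4$. Hence
$\tilde H\in U^+(R/4,\rho+C\eta,\eta/2)$. Since $\tilde H$ has the law of $H$,
the statement for the plus sign follows.

For the minus sign, let $G$ have parameter $\rho-2(C_0+1)\eta$, and put
$G^-(x,m)=-G(-x,m)$. This is a height function, it is Gibbs in $\Lambda$, and
\eqref{TwoSided} holds with $\rho x/2-G^-$ in the middle. Repeat the argument
with the inequalities reversed, which the proof of Lemma \ref{Swap} allows.
\end{proof}

\subsection{Proof of Theorem \ref{FlatTheorem}}\label{Iteration}

By compactness, we may assume that the laws of $H_N$ converge locally to some
$\mu$, which is then a half-plane Gibbs measure. Fix $\rho<\rho_0<\rho'<1$, and
take the constants of Proposition \ref{Step} for $I=[\rho_0,\rho']$. Choose
$\delta>0$ and $r_*\ge R_*$ so that
\begin{equation}\label{Small}
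2\delta+4r_*^{-1/4}\le\min\Bigl(\eta_*,\ \frac{\rho'-\rho_0}{C+8}\Bigr).
\end{equation}

Fix an even $m$ and $r\ge r_*$. The function $H=H_N(\cdot,m+\cdot)$ is Gibbs
in $B_R$ for $R=R_N-|m|$, and it lies in $U^+(R,\rho_0,\delta)$ with
probability $1-o(1)$ as $N\to\infty$. Define
\[
r_k=4^{-k}R,\qquad\eta_k=\max\bigl(2^{-k}\delta,\ r_k^{-1/4}\bigr),\qquad
\rho_{k+1}=\rho_k+C\eta_k,
\]
and consider only those $k\ge0$ with $r_k\ge r$. Summing geometric series over
these $k$, we get $\sum\eta_k\le2\delta+4r^{-1/4}$ and $\sum1/r_k\le2/r$. By
\eqref{Small}, $\eta_k\le\eta_*$ and $\rho_k+8\eta_k\le\rho'$. Also
$\eta_{k+1}\ge\eta_k/2$. So Proposition \ref{Step} applies at each scale. With
probability at least $1-2/r-o(1)$, we have $H\in U^+(r_k,\rho_k,\eta_k)$ for
all such $k$.

On this event, let $x\le R$ be even. If $x>r$, choose $k$ with
$r_k/4<x\le r_k$. Then
\[
H(x,0)\le\rho_kx/2+\eta_kr_k\le(\rho_k+8\eta_k)x/2\le\rho'x/2.
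\]
If $0\le x\le r$, then $H(x,0)\le r$. Let $N\to\infty$ with $x$ in a bounded
range, and then let the range grow. We obtain
\[
\mu\Bigl(\sup_{x\ge0}\bigl(H(x,m)-\rho'x/2\bigr)>r\Bigr)\le\frac2r
\qquad\text{for all even $m$ and all }r\ge r_*.
\]
By Proposition \ref{Sandwich}, $\mu\preceq\PP_{\rho'}$. Letting
$\rho'\downarrow\rho$ gives $\mu\preceq\PP_\rho$.

If $\rho>0$, the same argument with $U^-$ and $0<\rho'<\rho_0<\rho$ gives
$\PP_\rho\preceq\mu$. If $\rho=0$, this inequality is trivial. Thus
$\mu=\PP_\rho$. \qed

\section{Asymptotics at the Wall}\label{Asymptotics}

Fix $\tau>0$ and set $\DD=[0,1]\times[-\tau,\tau]$. Let $H_N$ be random height
functions with a wall, such that $H_N$ is Gibbs in $N\DD$. We call a nonrandom
continuous function $h$ on $\DD$ their \emph{limit shape} if
\[
\max_{v\in N\DD\cap V}\bigl|N^{-1}H_N(v)-h(v/N)\bigr|\to0
\quad\text{in probability}.
\]
Here $N$ may run over any sequence tending to infinity. A limit shape is
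admissible in the sense of Appendix \ref{App}, and $0\le h\le x/2$. We write
$z=(x,m)$.

\subsection{Limit Shape}\label{LimitShape}

\begin{proposition}\label{Differentiable}
Let $h$ be a limit shape with $h(1,0)<\frac12$. Then there is $\rho\in[0,1)$
such that $h(z)=\rho x/2+o(|z|)$ as $z\to0$.
\end{proposition}

The proof uses a maximum principle. The triangle $\mathcal T$, the function
$\sigma$ and the matrix $\Sigma$ are defined in Appendix \ref{App}. Let
$\Omega$ be a bounded open set. Call $\varphi\in C^2(\overline\Omega)$ a
\emph{strict supersolution} if, on $\overline\Omega$, the gradient
$\nabla\varphi$ lies in the interior of $\mathcal T$ and
$\tr\bigl(\Sigma(\nabla\varphi)\nabla^2\varphi\bigr)<0$.

\begin{lemma}\label{Maximum}
If $h$ is a limit shape and $\varphi$ is a strict supersolution on
$\Omega\subset\DD$, then the maximum of $h-\varphi$ over $\overline\Omega$ is
attained on the boundary of $\Omega$.
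\end{lemma}
\begin{proof}
Given its values outside $N\DD\cap\{x\ge2\}$, the function $H_N$ is uniformly
distributed. We can choose these values for each $N$ so that the conditional
laws still have limit shape $h$. By Proposition \ref{CKPProp}, $h$ maximizes
$\int\sigma(\nabla h)$ among admissible functions with its boundary values.

Add a constant to $\varphi$ so that the maximum of $h-\varphi$ on the boundary
of $\Omega$ is $0$. Let $f=\max(h-\varphi,0)$ on $\Omega$ and $f=0$ elsewhere.
Then $h-f$ is admissible and has the boundary values of $h$. By concavity of
$\sigma$ and integration by parts,
\[
0\le\int_{\{f>0\}}\bigl(\sigma(\nabla h)-\sigma(\nabla\varphi)\bigr)
\le\int_\Omega(\nabla\sigma)(\nabla\varphi)\cdot\nabla f
=\pi^2\int_\Omega f\,\tr\bigl(\Sigma(\nabla\varphi)\nabla^2\varphi\bigr).
\]
Hence $f=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Differentiable}]
Let $\rho$ be the infimum of all $\rho'$ such that $h\le\rho'x/2+o(|z|)$ as
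$z\to0$. Then $0\le\rho\le1$ and $h\le\rho x/2+o(|z|)$.

\emph{Step 1: $\rho<1$.} Choose $c>0$ and $\tau'\in(0,\tau]$ with
$h(1,m)\le\frac12-c$ for $|m|\le\tau'$. On
$\Omega=(0,1)\times(-\tau',\tau')$ consider
\[
\varphi=\frac x2-\varepsilon\Bigl(x+x^2-\frac{2m^2}{\tau'^2}\Bigr),
\qquad0<\varepsilon\le c/2.
\]
On the sides $x=0$ and $|m|=\tau'$ we have $\varphi\ge x/2\ge h$. On the side
$x=1$ we have $\varphi\ge\frac12-2\varepsilon\ge h$. For small $\varepsilon$
the gradient of $\varphi$ is interior to $\mathcal T$. At this gradient the
quantities in \eqref{SigmaMatrix} satisfy $c_0\ge\cot6\pi\varepsilon$ and
$c_\pm=O(\varepsilon)$. Therefore, for small $\varepsilon$,
\[
\tr\bigl(\Sigma(\nabla\varphi)\nabla^2\varphi\bigr)
=-8\varepsilon c_0+O(\varepsilon^2)<0.
\]
Lemma \ref{Maximum} gives $h\le\varphi$ on $\overline\Omega$, so
$\rho\le1-2\varepsilon$.

If $\rho=0$ we are done, because $h\ge0$. Assume $0<\rho<1$. The functions
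$h(rz)/r$ are uniformly Lipschitz and vanish at $0$. It suffices to show that
every locally uniform limit $g$ of these functions, along a sequence
$r_j\to0$, equals $\rho x/2$. Such a $g$ is defined on the half-plane $x\ge0$
and satisfies $g\le\rho x/2$. It also satisfies the conclusion of Lemma
\ref{Maximum}, which is preserved by rescaling and by uniform limits. Suppose
that $g\ne\rho x/2$.

\emph{Step 2: $g\le\rho_0x/2+O(|z|^2)$ near $0$, for some
$\rho_0\in(0,\rho)$.} Let $z_0=(x_0,m_0)$ be a point where $g<\rho x/2$; then
$x_0>0$. Choose $d\in(0,x_0)$ so that $g<\rho x/2$ on the closed disc of
radius $d$ about $z_0$. Set
\[
\psi(z)=e^{-\lambda|z-z_0|^2}-e^{-\lambda x_0^2},\qquad
\Omega=\{d<|z-z_0|<x_0\}.
\]
The Hessian of $\psi$ is a positive multiple of
$2\lambda(z-z_0)(z-z_0)^{T}-\mathrm{Id}$. So for large $\lambda$ we have
$\tr(\Sigma(\rho/2,0)\nabla^2\psi)>0$ on $\overline\Omega$. For small
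$\varepsilon>0$, the function $\rho x/2-\varepsilon\psi$ is then a strict
supersolution on $\Omega$, and it is at least $g$ on both boundary circles.
Since $\psi\le0$ outside the larger circle, we conclude that
\begin{equation}\label{Hopf}
g\le\rho x/2-\varepsilon\psi\qquad\text{for }|z-z_0|\ge d,\ x\ge0.
\end{equation}
Thus the open set $\{g<\rho x/2\}$ contains, with each point $z_0$, the open
disc of radius $x_0$ about it. It is therefore relatively closed in $\{x>0\}$,
and so it is all of $\{x>0\}$. We may now take $z_0=(1,0)$. Then
$\psi=2\lambda e^{-\lambda}x+O(|z|^2)$, and \eqref{Hopf} gives the claim.

\emph{Step 3: a contradiction.} Take the constants of Proposition \ref{Step}
for $I=[\rho_0,\rho]$. For $\rho'\in I$, $0<\eta<\eta_*$ and $B_r\subset\DD$,
\begin{equation}\label{Macro}
h\le\frac{\rho'x}2+\eta r\ \text{ on }B_r\quad\Longrightarrow\quad
h\le\frac{(\rho'+C\eta)x}2+\frac\eta2\cdot\frac r4\ \text{ on }B_{r/4}.
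\end{equation}
To see this, apply that proposition to $H_N$ with $R=rN$ and any
$\eta'\in(\eta,\eta_*)$, let $N\to\infty$, and then let $\eta'\downarrow\eta$.

Fix $\eta\in(0,\eta_*)$ with $\rho_0+2C\eta<\rho$. By Step 2,
$g\le\rho_0x/2+\eta s/2$ on $B_s$ for some $s>0$. Hence
$h\le\rho_0x/2+\eta r$ on $B_r\subset\DD$, where $r=sr_j$ and $j$ is large.
Iterating \eqref{Macro}, we get for all $k\ge0$
\[
h\le(\rho_0+2C\eta)x/2+2^{-k}\eta\cdot4^{-k}r\quad\text{on }B_{4^{-k}r}.
\]
So $h\le(\rho_0+2C\eta)x/2+o(|z|)$, which contradicts the definition of $\rho$.
\end{proof}

\subsection{Discrete Jacobi Limits}

\begin{theorem}\label{Main}
Let $H_N$ have a wall and be Gibbs in $[0,N]\times[-\tau N,\tau N]$. Assume
that the $H_N$ have a limit shape $h$ with $h(1,0)<\frac12$. Then
$\rho=\lim_{x\to0^+}2h(x,0)/x$ exists and lies in $[0,1)$, and the law of
$H_N$ converges locally to $\PP_\rho$.
\end{theorem}
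\begin{proof}
Proposition \ref{Differentiable} provides $\rho$. It also shows that the
hypothesis of Theorem \ref{FlatTheorem} holds with $R_N=r_NN$, if $r_N\to0$
slowly enough.
\end{proof}

\begin{theorem}\label{Uniform}
Fix $\tau,c,\varepsilon>0$ and a finite set $W\subset V$. There is $N_0$ such
that the following holds for all $N\ge N_0$. Let
$\Lambda\subset V\cap\{x\ge1\}$ be any finite set that contains
$([1,N]\times[-\tau N,\tau N])\cap V$. Let $H$ have a wall, be Gibbs in
$\Lambda$, and have arbitrary deterministic values outside $\Lambda$. If the
expected number of particles in $[0,N]\times\{0\}$ is at least $cN$, then for
some $\rho\in[0,1)$ the law of $H|_W$ is within $\varepsilon$, in total
variation, of its law under $\PP_\rho$.
\end{theorem}
\begin{proof}
It suffices to show that any sequence of such functions $H_N$, with
$N\to\infty$, has a subsequence that converges locally to some $\PP_\rho$ with
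$\rho<1$. The functions $N^{-1}\E H_N(N\,\cdot)$ are uniformly bounded and
uniformly Lipschitz. So along a subsequence they converge uniformly to a
function $h$ on $\DD$, and $h(1,0)\le\frac12-c$. By Lemma \ref{Variance},
$\Var(N^{-1}H_N(v))\le1/N$ on $N\DD$. Chebyshev's inequality on a fine finite
grid, together with the Lipschitz property of $H_N$, shows that $h$ is the
limit shape of the subsequence. Apply Theorem \ref{Main}.
\end{proof}

\begin{corollary}\label{Characters}
Let $w=2$, and fix $\tau,c,\varepsilon>0$ and a finite set $W\subset V$. The
following holds for all large $N$. Let $H$ be the height function of the
central measure of any irreducible representation of $SO(M)$, or of any
extreme character of $O(\infty)$, in which case we set $M=\infty$. Let $m$ be
even, with $\tau N+1\le m\le M-2-\tau N$. If the expected number of particles
in $[0,N]\times\{m\}$ is at least $cN$, then the law of
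$H(\cdot,m+\cdot)|_W$ is within $\varepsilon$ of its law under some $\PP_\rho$.
\end{corollary}
\begin{proof}
For an irreducible representation of $SO(M)$, the height function is
deterministic on levels $0$ and $M-1$ and for large $x$. So Theorem
\ref{Uniform} applies. By \cite{OO}, every extreme character of $O(\infty)$ is
a limit of normalized irreducible characters of $SO(M)$ as $M\to\infty$,
uniformly on each fixed $SO(k)$. Its central measure is therefore a local
limit of the measures just considered. Apply the first case with $c/2$ and
$\varepsilon/2$.
\end{proof}

\noindent\textbf{Remark.} For highest weights of $SO(M)$ with
$\lambda_1=O(M)$, all particles are within $O(M)$ of the wall. The hypothesis
then holds automatically, with $N$ a suitable multiple of $M$, at all even
levels $m$ with $m/M$ bounded away from $0$ and $1$.

For the Plancherel measure at time $tN$ and levels near $2lN$, the bulk
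density in \cite[Theorem 5.2]{BK} and Lemma \ref{Variance} give the limit
shape. Its density of particles at the wall is $\frac1\pi\arccos(1-l/t)$ for
$l<2t$, and $1$ for $l\ge2t$. Theorem \ref{Main} then yields the discrete
Jacobi kernel with $u=1-l/t$ in the first case and the packed configuration in
the second. This is \cite[Theorem 5.7]{BK}.

\subsection{Gibbs Measures on the Half-Plane}\label{Classification}

\begin{theorem}\label{Liouville}
Let $\mu$ be a half-plane Gibbs measure.

(a) The particles on level $0$ have positive upper density $\mu$-almost surely
if and only if $\mu$ is a mixture of the measures $\PP_\rho$, $0\le\rho<1$.

(b) The measure $\mu$ is shift invariant if and only if it is a mixture of the
measures $\PP_\rho$, $0\le\rho\le1$.
\end{theorem}
\begin{proof}
The ``if'' statements follow from Proposition \ref{Existence} and Lemma
\ref{Properties}(a).

(a) Let $\mu_N^\xi$ be the measure that is Gibbs in $B_N$ and has the values
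of the height function $\xi$ outside. By the backward martingale theorem, for
$\mu$-almost every $\xi$ the measures $\mu_N^\xi$ converge locally to the
conditional law $\mu^\xi$ of $\mu$ given the tail $\sigma$-algebra. Under
$\mu_N^\xi$, the number of particles in $[0,N]\times\{0\}$ differs from that
of $\xi$ by $O(1)$. So it is at least $cN$ along a subsequence, for some
$c=c(\xi)>0$. By the proof of Theorem \ref{Uniform}, $\mu^\xi=\PP_{\rho(\xi)}$
with $\rho(\xi)<1$. The function $\rho(\xi)$ is measurable, since it is the
density of holes under $\mu^\xi$. Thus $\mu=\int\PP_{\rho(\xi)}\,\mu(d\xi)$.

(b) Let $E$ be the event that the particles on level $0$ have density zero. It
is a tail event. It is also shift invariant, because
$|H(x,m+2)-H(x,m)|\le1$. So conditioning on $E$, or on its complement,
preserves the Gibbs property and shift invariance. By (a), we may assume that
$\mu(E)=1$. For each $\rho\in(0,1)$, the variables $D_m^-$ of Proposition
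\ref{Sandwich} are then finite and identically distributed. Hence
$\PP_\rho\preceq\mu$, and letting $\rho\to1$ gives $\PP_1\preceq\mu$. Since
$\PP_1$ is concentrated on the largest height function with a wall,
$\mu=\PP_1$.
\end{proof}

\noindent\textbf{Remark.} The assumptions on the number of particles in
Theorems \ref{Main}, \ref{Uniform} and \ref{Liouville}(a) cannot be removed.
Let $H^*(x,m)=\frac12\max(0,x-|m|)$, which has no particles on level $0$.
Suppose that $H$ has a wall and agrees with $H^*$ outside a finite set. Then
$H=H^*$ on level $0$, so $H(x,m)\ge H(x-|m|,0)=H^*(x,m)$. Following a diagonal
to the right and away from level $0$ gives $H\le H^*$. So the delta measure at
$H^*$ is a half-plane Gibbs measure, and it is not shift invariant.

\appendix
\section{Generalities on Determinantal Processes and Limit Shapes}\label{App}

A random subset of a countable set is \emph{determinantal} with kernel $K$ if
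it contains distinct points $p_1,\dots,p_k$ with probability
$\det[K(p_i,p_j)]$. Its complement is then determinantal with kernel
$\delta-K$. The first statement below is a special case of the Eynard--Mehta
theorem, see \cite{BR}.

\begin{proposition}\label{EM}
Let $A$ be a symmetric matrix indexed by a finite set. Let
$Y_m=\{y_1^m,\dots,y_k^m\}$, $0\le m\le M$, be random subsets with joint law
proportional to
\[
\det[\phi_i(y^0_j)]\prod_{m=0}^{M-1}\det[A(y_i^m,y_j^{m+1})]\,\det[\psi_i(y_j^M)].
\]
Suppose that $\langle A^M\phi_i,\psi_j\rangle=g_i\delta_{ij}$ with $g_i\ne0$.
Then the set of all $(y_i^m,m)$ is determinantal with kernel
\[
-\one_{m_1>m_2}A^{m_1-m_2}(y_1,y_2)
+\sum_{i=1}^kg_i^{-1}(A^{m_1}\phi_i)(y_1)\,(A^{M-m_2}\psi_i)(y_2).
\]
\end{proposition}

The next statement combines \cite[Theorem 7]{HKPV} with Hoeffding's inequality.

\begin{proposition}\label{Hoeffding}
For a determinantal process with Hermitian kernel, the number $X$ of points in
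a set of $k$ sites is distributed as a sum of $k$ independent Bernoulli
variables. In particular, $\Prob(|X-\E X|>s)\le2e^{-2s^2/k}$.
\end{proposition}

Let $\mathcal T=\{(s,t):|t|\le s\le\frac12\}$. A Lipschitz function is
\emph{admissible} if its gradient lies in $\mathcal T$ almost everywhere. The
slope $(s,t)$ corresponds to lozenge proportions $1-2s$, $s-t$, $s+t$. Up to a
positive factor, the entropy of this slope is
\[
\sigma(s,t)=\Lob(\pi(1-2s))+\Lob(\pi(s-t))+\Lob(\pi(s+t)),
\]
where $\Lob(\theta)=-\int_0^\theta\log(2\sin\theta')\,d\theta'$. In the
interior of $\mathcal T$, put $c_0=\cot\pi(1-2s)$ and $c_\pm=\cot\pi(s\mp t)$.
Then
\begin{equation}\label{SigmaMatrix}
\Sigma(s,t):=-\frac1{\pi^2}\nabla^2\sigma(s,t)=
\begin{pmatrix}4c_0+c_++c_-&c_--c_+\\c_--c_+&c_++c_-\end{pmatrix}.
\end{equation}
Here $c_++c_->0$ and $\det\Sigma=4(c_0c_++c_0c_-+c_+c_-)=4$. So $\Sigma$ is
positive definite, and $\sigma$ is concave on $\mathcal T$. The last statement
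is the variational principle of Cohn, Kenyon and Propp \cite{CKP}; for
lozenges, see also \cite{G,A}.

\begin{proposition}\label{CKPProp}
Let $\Lambda_N$ be the set of points of $V$ in a rectangle whose sides are
within $O(1)$ of those of $N\DD$. Let $\xi_N$ be height functions on
$\Lambda_N\cup\partial\Lambda_N$ such that $N^{-1}\xi_N(N\,\cdot)$ converges
uniformly to an admissible function $g$ on $\DD$. Let $H_N$ be uniformly
distributed among height functions equal to $\xi_N$ on $\partial\Lambda_N$.
Then $N^{-1}H_N(N\,\cdot)$ converges uniformly, in probability, to the unique
maximizer of $\int_\DD\sigma(\nabla h)$ among admissible functions $h$ that
equal $g$ on the boundary of $\DD$.
\end{proposition}

\end{document}
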